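\documentclass{amsart}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cO{{\rm O}}
\def\co{{\rm o}}

\begin{document}

\title{Integer Multipliers and Maximum Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We treat two questions on the arithmetic of periodic orbits of smooth
dynamical systems. (i) Milnor conjectured, and Ji and Xie proved, that a
rational map with integer multipliers is a quotient of an affine map. We
prove the same for real maps with only two derivatives. A topologically
exact $C^2$ covering of the circle with integer multipliers is smoothly
conjugate to a power map. A topologically exact $C^2$ interval map with
nondegenerate critical points and integer multipliers is conjugate to a
Chebyshev polynomial, up to sign, and the conjugacy is smooth in the
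interior. The exponent $2$ is optimal: uncountably many non-conjugate
expanding circle maps have integer multipliers and are $C^{1+\alpha}$ for
every $\alpha<1$. (ii) If all the periods in a hyperbolic basic set of a
$C^\infty$ flow are logarithms of prime powers, then only one prime occurs.
Hence, in every dimension, a smooth flow with a transverse homoclinic orbit
cannot have the Riemann zeta function, or any Dedekind zeta function, as its
dynamical zeta function.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $d\ge2$. Our starting point is the set $Z(d)$ of expanding maps $f$ of
the circle $S$, of degree $d$, such that
\begin{enumerate}
\item[(i)] $f'$ is H\"older continuous, and
\item[(ii)] the {\it multiplier} $(f^n)'(x)$ is an integer for every periodic
point $x$, where $n$ is the period of $x$.
\end{enumerate}
Pinto and Sullivan \cite{PS} classified the maps satisfying (i) by their
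solenoid functions, and computed from these functions the maximum smoothness
attained in each smooth conjugacy class. Condition (ii) does not say which
integer belongs to which orbit, and it does not mention smoothness. We show
that it nevertheless bounds the maximum smoothness of every class other than
that of $z\mapsto z^d$, and that the bound is exactly two derivatives.

The bound holds without expansion, and critical points can be allowed. A map
$f:M\to M$ is {\it topologically exact} if every nonempty open set is mapped
onto $M$ by some iterate. The Chebyshev polynomial $P_d:[-1,1]\to[-1,1]$ is
given by $P_d(\cos\theta)=\cos d\theta$.

\begin{theorem}\label{rigid}
Let $f:M\to M$ be a topologically exact $C^2$ map such that the multiplier of
every repelling periodic orbit is an integer.
\begin{enumerate}
\item[A)] If $M$ is the circle and $f'$ does not vanish, then $f$ is conjugate
by a $C^2$ diffeomorphism to $z\mapsto z^d$, where $|d|\ge2$.
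\item[B)] If $M$ is a compact interval and $f''\ne0$ at every critical point,
then $f$ is conjugate to $P_d$ or $-P_d$, where $d\ge2$, by a homeomorphism
which is a $C^2$ diffeomorphism between the interiors.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{flexible}
For every $d\ge2$, the set $Z(d)$ contains uncountably many maps $f$ such that
$$|f'(x)-f'(y)|\le C|x-y|\log^2\frac1{|x-y|}
\qquad\text{for } 0<|x-y|\le\frac12 .$$
No two of them are $C^1$ conjugate, and none is $C^1$ conjugate to a $C^2$ map.
\end{theorem}

These theorems are proved in Sections \ref{pfrigid} and \ref{pfflexible}.
For $d=2$, Table 1 restates them in terms of the solenoid function $s$ and
the cross ratio function $cr$, using \cite[Theorem 2]{PS}. We do not know
what happens when $f'$ is Lipschitz.

\bigskip
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
Smoothness of $f$ & Condition on $s$ or $cr$ & Classes in $Z(2)$\\
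\hline\hline
$C^{1+\alpha}$ for all $\alpha<1$ & $s$ is $\alpha$-H\"older for all $\alpha<1$
& uncountably many\\
\hline
$C^2$ & & only $s\equiv1$\\
\hline
$C^{2+\alpha}$, $0<\alpha\le1$ & $cr$ is $(1+\alpha)$-H\"older & only $s\equiv1$\\
\hline
\end{tabular}

\medskip
Table 1.
\end{center}
\bigskip

Milnor \cite{Mi} conjectured that a rational map with integer multipliers is a
power map, a Chebyshev map or a Latt\`es map. Ji and Xie \cite{JX} proved
this. Huguin \cite{Hu} extended it to multipliers in a number field, and Buff,
Gauthier, Huguin and Raissy \cite{BGHR} to entire maps. These proofs use
complex analyticity. For smooth real maps, the classical rigidity theorems
(cf. \cite{SS} and \cite{MM}) assume that the multiplier of each orbit is
given. Drach and Kaloshin \cite{DK} obtain local rigidity from the unmarked
multipliers under a sparsity condition. In Theorem \ref{rigid} no multiplier
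is prescribed, and $f$ is not assumed to be close to the model.

The second question concerns flows. Let $\ell(\gamma)$ be the least period of
a closed orbit $\gamma$. The {\it norm} of $\gamma$ is $e^{\ell(\gamma)}$, and
the {\it zeta function} of the flow is
$$\zeta(s)=\prod_\gamma\left(1-e^{-s\ell(\gamma)}\right)^{-1}.$$
For the suspension of an expanding map $f$ under $\log f'$, the norms are the
multipliers. Closed orbits of hyperbolic flows are distributed like prime
numbers \cite{PP}. Berry and Keating \cite{BK} proposed that the zeros of the
Riemann zeta function come from quantizing a chaotic flow whose norms are
exactly the primes, and Deninger \cite{De} asked for flows whose norms are
those of the prime ideals of a number field.

A {\it basic set} is a compact, transitive, locally maximal hyperbolic set
without rest points.

\begin{theorem}\label{flows}
Let $\Lambda$ be a basic set of a $C^\infty$ flow on a manifold of any finite
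dimension. If the norm of every closed orbit in $\Lambda$ is a prime power,
then all these norms are powers of the same prime.
\end{theorem}

\begin{corollary}\label{riemann}
If a $C^\infty$ flow has a hyperbolic closed orbit with a transverse
homoclinic orbit, then its zeta function is not the Dedekind zeta function of
a number field. In particular, it is not the Riemann zeta function.
\end{corollary}

Both are proved in Section \ref{pfflows}. They say that a smooth basic set
with prime power norms behaves like a variety over a finite field. In
particular, the flow of Berry and Keating does not exist if it is to be smooth
and to contain a horseshoe. The results do not apply to flows without
transverse homoclinic orbits, or to phase spaces which are not manifolds, such
as those allowed in \cite{De}. We also do not classify the basic sets whose
norms are arbitrary integers.

\subsection{Integer multipliers and nonlinearity of two contractions}

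We deduce Theorem \ref{rigid} from a local statement, which involves a single
homoclinic orbit.

\begin{theorem}\label{local}
Let $J=[-\delta,\delta]$, let $\lambda\ge2$ be an integer, and let
$g_0(x)=x/\lambda$. Let $g:J\to J\setminus\{0\}$ be a $C^2$ map with
$0<|g'|<1$. Suppose that, for every finite composition $h$ of the maps $g_0$
and $g$, the value of $1/h'$ at the fixed point of $h$ is an integer. Then
$g''(0)=0$.
\end{theorem}

Section \ref{seclocal} contains the proof. Its first step is taken from
\cite{JX}: the multipliers of the orbits which approach a homoclinic orbit
have the form $A\lambda^n+B+\co(1)$, and integrality forces the error to vanish
for large $n$. This gives a differential equation along one sequence of
points. For a holomorphic map the identity theorem extends it to a
neighbourhood, but a $C^2$ map is not constrained by its values on a sequence.

The new step is to apply the same argument to the numbers $B$, which lie in a
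fixed lattice. This gives exact equations at a set of points whose density
increases as the error in the differential equation decreases. Comparing the
density with the error shows that the error is zero on a Cantor set.

\subsection{Notation}
We write $a\asymp b$ if $C^{-1}\le a/b\le C$, where $C$ does not depend on the
quantities that are being varied. An {\it exponential polynomial} is a finite
sum of sequences $cn^j\omega^n$, with $c,\omega\in\C$ and $j\ge0$. The
{\it nonlinearity} of a local diffeomorphism $h$ of the line is $N_h=h''/h'$.
It satisfies
\begin{equation}\label{chain}
N_{h\circ k}=N_k+(N_h\circ k)\,k' .
\end{equation}

\section{Integer multipliers on the circle and on the interval}

In this section we prove Theorem \ref{rigid}, assuming Theorem \ref{local},
and then we construct the maps of Theorem \ref{flexible}.

\subsection{The affine structure determined by a repelling point}

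Let $f$ be as in Theorem \ref{rigid}. It has finitely many critical points.
By exactness, some iterate maps two disjoint closed intervals onto $M$, so $f$
has positive entropy. A piecewise monotone $C^1$ map of the circle or the
interval with positive entropy has infinitely many repelling periodic orbits
\cite{KM}. Hence there is a repelling periodic point $p$, in the interior of
$M$, which is not in the forward orbit of any critical point.

Choose $q$ such that $f^q(p)=p$ and $\lambda=(f^q)'(p)$ is positive. Then
$\lambda$ is an integer and $\lambda\ge2$. By \cite{St1}, $f^q$ is $C^2$
linearizable at $p$. The linearization extends to a $C^2$ map $\pi:\R\to M$
with
$$\pi(\lambda x)=f^q(\pi(x)),\qquad \pi(0)=p,\qquad \pi'(0)=1 .$$
By exactness, $\pi$ is onto. We call $t\in\R$ {\it regular} if $\pi'(t)\ne0$.
By the choice of $p$, all points of $\pi^{-1}(p)$ are regular. A {\it chart}
is a local inverse of $\pi$ at a regular point. For an expanding circle map,
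these are the solenoidal charts of \cite{PS} given by a periodic leaf.

\begin{lemma}\label{cover}
The domains of the charts cover the interior of $M$.
\end{lemma}

\begin{lemma}\label{overlap}
The overlap maps of the charts are affine.
\end{lemma}

\begin{lemma}\label{affine}
In the charts, $f$ is affine near every interior point $z$ with $f'(z)\ne0$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{cover}.}
In case A) all points are regular. In case B), let $\pi'(t)=0$ and write
$\pi(x)=f^{qj}(\pi(\lambda^{-j}x))$ with $j$ large. The orbit of
$\pi(\lambda^{-j}t)$ meets a critical point within $qj$ steps. The first one
that it meets is interior to $M$, so it is a turning point. Since $f$ is
strictly monotone on each side of every point, $t$ is a strict local extremum
of $\pi$. Now let $y$ be interior to $M$. The function $\pi-y$ changes sign,
so its zeros are not all strict local extrema. Hence one of them is regular.
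\qed

\bigskip
\noindent{\bf Proof of Lemma \ref{overlap}.}
For $t\in\pi^{-1}(p)$, let $\tau_t$ be the germ at $0$ defined by
$\tau_t(0)=t$ and $\pi\circ\tau_t=\pi$. We first prove that $\tau_t''(0)=0$.
This is clear for $t=0$. For $t\ne0$, take $J$ small and $m$ large, so that
$\pi'\ne0$ on $J$, and $g=\lambda^{-m}\tau_t$ maps $J$ into $J\setminus\{0\}$
with $0<|g'|<1$. On $J$ we have
$$f^q\circ\pi\circ g_0=\pi\qquad\text{and}\qquad f^{qm}\circ\pi\circ g=\pi .$$
Thus every composition $h$ of $g_0$ and $g$ satisfies $f^n\circ\pi\circ h=\pi$
for some $n\ge1$. If $h(x)=x$, then $\pi(x)$ is fixed by $f^n$ and
$(f^n)'(\pi(x))=1/h'(x)$. This is a power of the multiplier of a repelling
orbit, so it is an integer. Theorem \ref{local} gives $\tau_t''(0)=0$.

Now let $\tau$ be any overlap map, so that $\pi\circ\tau=\pi$. By exactness,
the points $x$ such that $\pi(\lambda^nx)=p$ for some $n\ge0$ are dense in the
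domain of $\tau$. For such a point, put $t=\lambda^nx$ and
$t'=\lambda^n\tau(x)$. The map $y\mapsto\lambda^n\tau(\lambda^{-n}y)$ preserves
$\pi$ and sends $t$ to $t'$, so it equals $\tau_{t'}\circ\tau_t^{-1}$ near $t$.
Hence $\tau''(x)=0$. By continuity, $\tau''\equiv0$.
\qed

\bigskip
\noindent{\bf Proof of Lemma \ref{affine}.}
Since $f^{qn}(\pi(x))=\pi(\lambda^nx)$, the map $f^{qn}$ is affine near every
interior point where its derivative is not zero. Let $u$ be a chart near
$f(p)$, translated so that $u(f(p))=0$. Then $u\circ f\circ\pi$ is a $C^1$ germ
at $0$ which commutes with multiplication by $\lambda$, so it is linear. Thus
$f$ is affine near $p$. Let $z=\pi(t)$, with $t$ regular and $f'(z)\ne0$. For
$n$ large, the identity
$$f(\pi(x))=f^{qn}\circ f\circ\pi(\lambda^{-n}x)$$
expresses $f\circ\pi$ near $t$ as a composition of local diffeomorphisms, each
of which is affine.
\qed

\subsection{Proof of Theorem \ref{rigid}}\label{pfrigid}

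\noindent{\it Case A).} The map $\pi$ lifts to an increasing embedding
$\R\to\R$, which conjugates multiplication by $\lambda$ with the restriction of
a lift of $f^q$. A finite endpoint of its image would be a fixed point
attracting from one side, and this contradicts exactness. So $\pi$ is a
universal covering. By Lemma \ref{overlap}, a generator of its deck group is
affine. It has no fixed point, so it is a translation. Thus $\pi$ induces a
$C^2$ diffeomorphism $\R/c\Z\to S$. By Lemma \ref{affine}, in this coordinate
$f$ is $x\mapsto dx+b$, where $d$ is the degree of $f$. Exactness gives
$|d|\ge2$, and a translation removes $b$.

\bigskip
\noindent{\it Case B).} By Lemmas \ref{cover} and \ref{overlap}, there is a
$C^2$ diffeomorphism $\psi$ from the interior of $M$ onto an open interval
which is affine in every chart. By Lemma \ref{affine}, the map
$\Theta=\psi\circ f\circ\psi^{-1}$ is affine and nonconstant in the interior of
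each lap.

By exactness $f$ has an interior critical point. Let $c$ be any such point.
If $f(c)$ were interior, then $\Theta$ would be $C^1$ near $\psi(c)$ with zero
derivative at $\psi(c)$, which is impossible. So $e=f(c)$ is an endpoint of
$M$. Since $\Theta$ has finite one-sided limits at $\psi(c)$, the map $\psi$
has a finite limit at $e$. If $x<c<x'$ and $f(x)=f(x')$, then
$(x'-c)/(c-x)\to1$ as $x,x'\to c$, because $f''(c)\ne0$. Hence the slopes of
$\Theta$ on the two sides of $\psi(c)$ have the same absolute value.

Let $e'$ be the other endpoint. By exactness, $e'$ has a preimage different
from $e'$. This preimage is $e$ or an interior critical point, so $\psi$ also
has a finite limit at $e'$. Therefore $\psi$ extends to a homeomorphism from
$M$ onto a compact interval, and $\Theta$ is continuous and piecewise affine
with slopes $\pm\sigma$ for a single number $\sigma$.

Call a point of $M$ {\it singular} if the difference quotients of $\psi$ at
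that point are unbounded. Interior points are not singular. For every $z\in M$
and all $x$ near $z$,
$$|\psi(f(x))-\psi(f(z))|=\sigma|\psi(x)-\psi(z)| .$$
Hence the image of an interior critical point is singular, and so is the image
of a singular point. It follows that $e$ and $e'$ are singular, and then that
their images are endpoints. So every lap of $\Theta$ is mapped onto the whole
interval, and $\sigma$ is the number $d$ of laps. If we normalize
$\psi(M)=[0,\pi]$, then $\cos\circ\,\psi$ conjugates $f$ to $P_d$ or $-P_d$.
\qed

\subsection{Isolated points of periodic orbits}

Here we show that every periodic orbit has a point near which the map can be
changed without affecting any other orbit of equal or smaller period. The
choice of an extremal point is modelled on the proof of the critical
factorization theorem for words in \cite{CP}. We take $S=\R/\Z$.

\begin{lemma}\label{isolated}
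Let $f:S\to S$ be a $C^1$ map with $f'>1$, and let $O$ be a periodic orbit of
least period $n\ge2$. Let $x$ be the right endpoint of a longest arc of
$S\setminus O$. Let $A$ be the open arc of length $1/n$ centred at $x$, and let
$A'$ be the component of $f^{-n}(A)$ containing $x$. Then $x$ is the only
point of $A'$ with period at most $n$.
\end{lemma}

\noindent{\bf Proof:}
The open arc of length $1/n$ to the left of $x$ contains no point of $O$. For
$0\le j\le n$, the arc $f^j(A')$ has length at most $1/n$, and $f^{n-j}$ maps it
increasingly onto $A$. Suppose that $y\in A'$, $y\ne x$, and $f^m(y)=y$ with
$1\le m\le n$. The branch $A\to A'$ of $f^{-n}$ is a contraction, so $m<n$.
Since $f^m$ fixes $y$ and expands, $x$ lies strictly between $y$ and $f^m(x)$ in
the arc $f^m(A')$. If $y>x$, then $f^m(x)$ lies to the left of $x$, at distance
less than $1/n$. If $y<x$, then $x<f^m(x)$ in $f^m(A')$, and applying $f^{n-m}$
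gives $f^{n-m}(x)<x$ in $A$. Both cases contradict the choice of $x$.
\qed

\subsection{Proof of Theorem \ref{flexible}}\label{pfflexible}

Fix a $C^\infty$ function $\chi$ supported in $(-1/2,1/2)$, with $\chi(0)=0$
and $\chi'(0)=1$. Let $n_0$ be large, and choose any sequence
$\epsilon_n\in\{1,2\}$, $n\ge n_0$. Starting from $f_{n_0-1}(x)=dx$, we construct
$C^\infty$ maps $f_n$ of degree $d$ such that
\begin{equation}\label{bound}
\|f_n'-d\|_{C^{1/2}}\le\frac12 ,
\end{equation}
and such that the orbits of period at most $n$ have integer multipliers. By
(\ref{bound}), we have $f_n'\ge3/2$, and the inverse branches of all iterates
have distortion bounded by an absolute constant $D$.

Suppose that $f_{n-1}$ is given. For each orbit $O$ of least period $n$, let
$\mu_O\ge(3/2)^n$ be its multiplier, let $x_O$ be the point given by Lemma
\ref{isolated}, and put
$$r_O=\frac1{2Dn\mu_O},\qquad
\delta_O=\frac{\lfloor\mu_O\rfloor+\epsilon_n}{\mu_O}-1\le\frac2{\mu_O}.$$
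No other point of period at most $n$ is at distance less than $r_O$ from
$x_O$. Define
$$f_n(x)=f_{n-1}(x)+\sum_O\delta_O\,f_{n-1}'(x_O)\,r_O\,
\chi\left(\frac{x-x_O}{r_O}\right).$$
The terms of the sum have disjoint supports. Hence $\Delta_n=f_n'-f_{n-1}'$
satisfies
\begin{equation}\label{increments}
|\Delta_n|\le C(2/3)^n\qquad\text{and}\qquad
|\Delta_n'|\le C\max_O\frac{\delta_O}{r_O}\le 4CDn ,
\end{equation}
where $C$ depends only on $d$ and $\chi$. So
$\|\Delta_n\|_{C^{1/2}}=\cO(n^{1/2}(2/3)^{n/2})$. These bounds are summable, and
(\ref{bound}) holds for all $n$ if $n_0$ is large.

The points of period at most $n$ for $f_{n-1}$ have the same orbits under
$f_n$. There are no new such points, because the $m$-th iterate of an expanding
map of degree $d$ has exactly $d^m-1$ fixed points. The multiplier of $O$
becomes $\lfloor\mu_O\rfloor+\epsilon_n$, and the multipliers of smaller period
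do not change. This completes the induction.

The $C^1$ limit $f$ of the maps $f_n$ is expanding. Its orbits of period at
most $n$, and their multipliers, are those of $f_n$. By (\ref{increments}), for
$t=|x-y|\le1/2$,
$$|f'(x)-f'(y)|\le C'\sum_n\min\{(2/3)^n,nt\}=\cO\left(t\log^2(1/t)\right).$$
So $f\in Z(d)$. If two sequences $(\epsilon_n)$ first differ at $n$, then the
sums of the multipliers of period $n$ of the two limit maps are different.
Hence these maps are not $C^1$ conjugate. Finally, the multipliers of period
$n_0$ exceed $d^{n_0}$. By Theorem \ref{rigid}, $f$ is not $C^1$ conjugate to a
$C^2$ map.
\qed

\section{Flows whose norms are prime powers}

In this section we prove that integer norms near a homoclinic orbit satisfy a
linear recurrence, and we deduce Theorem \ref{flows}.

\subsection{Periods near a homoclinic orbit}

Let $\gamma$ be a hyperbolic closed orbit, of period $\ell$, of a $C^\infty$
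flow, and let $\Gamma$ be a transverse homoclinic orbit of $\gamma$. Take a local
section through a point $0$ of $\gamma$, with return map $F$ and return time
$\rho$. Choose points $a$ and $b$ of $\Gamma$ in the local stable and the local
unstable manifold of $0$, respectively. Let $G$ be the transition map along
$\Gamma$ from a neighbourhood of $b$ to a neighbourhood of $a$, and let $\sigma$
be the transition time.

For every large $n$, there is a unique segment $z_0,\ldots,z_n$ of an orbit of
$F$ in the local section, with $z_0$ near $a$, $z_n$ near $b$ and $G(z_n)=z_0$.
Moreover $z_0\to a$ and $z_n\to b$ as $n\to\infty$ (see \cite{Sh}). The orbit of
$z_0$ under the flow closes up at time
$$\ell_n=\sum_{i=0}^{n-1}\rho(z_i)+\sigma(z_n).$$
Moving $a$ and $b$ along $\Gamma$ only shifts the index $n$.

\begin{lemma}\label{expansion}
The sequence $\ell_n-n\ell$ converges. There are an exponential polynomial
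$E(n)$ and a number $0<\nu<1$ such that $e^{\ell_n}=E(n)+\cO(\nu^n)$.
\end{lemma}

\begin{lemma}\label{oneprime}
Suppose that $e^\ell$ is a power of a prime $p$, and that $e^{\ell_n}$ is a prime
power for all large $n$. Then $e^{\ell_n}$ is a power of $p$ for all large $n$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{expansion}.}
Let $L$ be the semisimple part of $DF(0)$, and write
$z=(x,y)\in E^s\oplus E^u$. Fix $\kappa<1$ larger than the spectral radii of
$L|E^s$ and $L^{-1}|E^u$. Fix $k\ge1$ such that $\nu=e^\ell\kappa^k<1$.

\medskip
\noindent{\it First part: normal form.}
By the Poincar\'e--Dulac procedure and the theorem of Sternberg and Chen
(see \cite{St2}, \cite{Ch} and \cite{BrK}), there are $C^k$ coordinates near $0$
in which
$$F=L\circ U,\qquad \rho=\ell+\rho_0+\beta\circ F-\beta .$$
Here $U$ is a polynomial map which commutes with $L$ and has unipotent linear
part, $\rho_0$ is a polynomial with $\rho_0\circ L=\rho_0$ and $\rho_0(0)=0$, and
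$\beta$ is $C^k$.

We recall how the form of $\rho$ is obtained. Normalize $F$ in a class of
smoothness much higher than $k$. The non-resonant terms of $\rho$, up to any
given order, are removed by a polynomial coboundary. Write the remainder as
$\rho_1+\rho_2$, where $\rho_1$ vanishes to high order on $\{x=0\}$ and $\rho_2$
vanishes to high order on $\{y=0\}$. After a cut-off of $\rho_1$, $\rho_2$ and
the nonlinear part of $F$, this remainder is the coboundary of the $C^k$
function $\sum_{i\ge1}\rho_2\circ F^{-i}-\sum_{i\ge0}\rho_1\circ F^i$.

Since $U$ commutes with $L$, the local stable and unstable manifolds are
$\{y=0\}$ and $\{x=0\}$. Also $\rho_0$ vanishes on $\{y=0\}$. We shrink the
section so that $F$ expands an adapted norm of $y$ by at least $\kappa^{-1}$,
and we move $a$ and $b$ into it. Writing $z_i=(x_i,y_i)$, we get
$y_0=\cO(\kappa^n)$.

\medskip
\noindent{\it Second part: polynomial formulas for the iterates.}
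Let $N\ge2$, and let $\mathcal I$ be the ideal generated by the monomials of
degree $N$ in $y$. Composition with $U$ preserves $\mathcal I$. In complex
coordinates which diagonalize $L$, only finitely many monomials outside
$\mathcal I$ have a given eigenvalue under $L$. So each eigenspace of $L$ in
$\C[x,y]/\mathcal I$ has finite dimension. Composition with $U$ preserves this
eigenspace, and is unipotent on it because it is unipotent on the quotients of
the filtration by degree. Hence there is a map $V(i,z)=(V_x,V_y)$, polynomial
in $i$ and $z$, such that $V(0,z)=z$ and
$$U^i(z)\equiv V(i,z)\pmod{\mathcal I}\qquad\text{for all }i\ge0 .$$

We have $V_y(i,x,y)=A(i,x)y$ plus terms of higher order in $y$. Group the
coordinates of $y$ according to the moduli of the eigenvalues of $L$. Then
$A(i,x)$ is block triangular, with the same diagonal blocks as $DU(0)^i|E^u$.
So $\det A(i,x)=1$. Inverting the power series over the ring $\R[i,x]$, we get a
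polynomial map $Y$ such that $Y(i,x,0)=0$ and
\begin{equation}\label{inverse}
Y(i,x,V_y(i,x,y))\equiv y\pmod{\mathcal I}.
\end{equation}

Put $\hat z_i=L^iV(i,z_0)$. Let $Q\ge\|L\|$ be a Lipschitz constant of the
polynomial map $F$ on the $1$-neighbourhood of the section. It does not depend
on $N$. Since $U(V(i,z))\equiv V(i+1,z)$ modulo $\mathcal I$, we have
$$|F(\hat z_i)-\hat z_{i+1}|=\cO(n^CQ^n\kappa^{Nn})\qquad\text{for }0\le i<n,$$
where $C$ depends on $N$. Choose $N$ such that $Q^2\kappa^N<\kappa^{k+1}$. By
induction on $i$, for $n$ large,
\begin{equation}\label{shadow}
|z_i-\hat z_i|=\cO(\kappa^{(k+1)n})\qquad\text{for }0\le i\le n .
\end{equation}
By (\ref{inverse}) and (\ref{shadow}), the following equalities hold up to
errors $\cO(\kappa^{kn})$:
$$y_0=Y(n,x_0,L^{-n}y_n),\qquad x_n=L^nV_x(n,x_0,y_0),\qquad
\sum_{i<n}\rho_0(z_i)=\sum_{i<n}\rho_0(V(i,x_0,y_0)).$$
The same error bound holds after we substitute the first expression in the
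other two, since (\ref{shadow}) leaves room for polynomial factors in $n$. The
last sum is a polynomial in $(n,x_0,y_0)$ which vanishes for $y_0=0$. Therefore
\begin{equation}\label{cross}
\Big(x_n,\;y_0,\;\sum_{i<n}\rho_0(z_i)\Big)=\Psi(\xi_n';x_0,y_n),
\qquad \xi_n'=\xi_n+\cO(\kappa^{kn}).
\end{equation}
Here $\Psi(\xi;\cdot)=(\Psi_1,\Psi_2,\Psi_3)$ is the general polynomial map of
some fixed degree, with vector of coefficients $\xi$, and the entries of $\xi_n$
are exponential polynomials. The errors have been put in the constant
coefficients. Every term of $\xi_n$ contains an entry of $L^n|E^s$ or of
$L^{-n}|E^u$ as a factor, so $\xi_n=\cO(\kappa^n)$.

\medskip
\noindent{\it Third part: closing the orbit.}
By (\ref{cross}), the pair $(x,y)=(x_0,y_n)$ solves
$$(x,\Psi_2(\xi;x,y))=G(\Psi_1(\xi;x,y),y)$$
for $\xi=\xi_n'$. For $\xi=0$ this equation is $(x,0)=G(0,y)$. The points $a$ and
$b$ give a solution, which is nondegenerate because $\Gamma$ is transverse. By
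the implicit function theorem, $(x_0,y_n)$ is a $C^k$ function of $\xi_n'$ for $n$
large. Since
$$\ell_n-n\ell=\sum_{i<n}\rho_0(z_i)+\beta(z_n)-\beta(z_0)+\sigma(z_n),$$
we get $e^{\ell_n}=e^{n\ell}\Phi(\xi_n')$, where $\Phi$ is a positive $C^k$ function
near $0$. So $\ell_n-n\ell$ converges. Let $\Phi_0$ be the Taylor polynomial of
$\Phi$ of degree $k-1$. Then $E(n)=e^{n\ell}\Phi_0(\xi_n)$ is an exponential
polynomial, and $e^{\ell_n}-E(n)=\cO(e^{n\ell}\kappa^{kn})$.
\qed

\bigskip
\noindent{\bf Proof of Lemma \ref{oneprime}.}
Put $\mu_n=e^{\ell_n}$. By Lemma \ref{expansion}, the series $\sum\mu_nw^n$,
taken over large $n$, extends meromorphically to a disc of radius larger than
$1$. By Borel's theorem \cite{Bor}, a power series with integer coefficients
which has this property is a rational function. By Fatou's lemma \cite{Fa},
its denominator can be taken in $\Z[w]$ with constant term $1$. So there are
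integers $c_1,\ldots,c_r$, with $c_r\ne0$, and $n_1$ such that
$$\mu_{n+r}=c_1\mu_{n+r-1}+\cdots+c_r\mu_n\qquad\text{for }n\ge n_1 .$$
Hence $(\mu_n)_{n\ge n_1}$ is eventually periodic modulo every prime $q$, and it
is periodic modulo $q$ if $q$ does not divide $c_r$.

Suppose that a prime $q$ divides infinitely many terms. Then it divides all
the terms along an arithmetic progression, of step $m$ say, and these terms
are powers of $q$. Their successive ratios lie in $q^{\Z}$ and converge to
$e^{m\ell}$, by Lemma \ref{expansion}. So $q=p$. Consequently, a prime $q\ne p$
divides only finitely many terms, and divides none with $n\ge n_1$ unless it
divides $c_r$. Since $c_r$ has finitely many prime factors, the lemma follows.
\qed

\subsection{Proofs of Theorem \ref{flows} and Corollary \ref{riemann}}
\label{pfflows}

\noindent{\bf Proof of Theorem \ref{flows}.}
Let $\gamma\ne\gamma'$ be closed orbits in $\Lambda$ whose norms are powers of $p$
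and $p'$. By \cite{Bow}, the flow on $\Lambda$ is a finite-to-one factor of the
suspension of a transitive subshift of finite type under a H\"older roof
function. Choose periodic words $u$ and $u'$ which represent $\gamma$ and
$\gamma'$. Their roof sums are $j\ell(\gamma)$ and $j'\ell(\gamma')$, for some
positive integers $j$ and $j'$. Choose words $v$ and $v'$ such that the cyclic
words $u^nv(u')^mv'$ are admissible, and let $\ell(n,m)$ be their roof sums. Each
$\ell(n,m)$ is a multiple of the period of a closed orbit, so $e^{\ell(n,m)}$ is a
prime power. By H\"older continuity,
\begin{equation}\label{difference}
\ell(n,m+1)-\ell(n,m)\to j'\ell(\gamma')\qquad\text{as }m\to\infty,
\end{equation}
uniformly in $n$.

Fix $m$ large. The sequence $\ldots uu\,v(u')^mv'\,uu\ldots$ represents an orbit
which is asymptotic to $\gamma$ in both directions, and differs from $\gamma$
because it passes close to $\gamma'$. It lies in a hyperbolic set, so it is a
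transverse homoclinic orbit. For $n$ large, the closed orbit represented by
$u^nv(u')^mv'$ follows it once and stays near $\gamma$ for the rest of the time.
So $\ell(n,m)=\ell_{jn+c}$ for a constant $c$, where $(\ell_n)$ is the sequence
attached to this homoclinic orbit. By Lemma \ref{oneprime},
$\ell(n,m)\in(\log p)\Z$ for all $n$ large enough, depending on $m$. Now
(\ref{difference}) gives $j'\ell(\gamma')\in(\log p)\Z$, and so $p'=p$.
\qed

\bigskip
\noindent{\bf Proof of Corollary \ref{riemann}.}
Suppose that the two Euler products converge and agree in a half-plane.
Removing the factors of least norm one at a time, we see that the closed orbits
correspond bijectively to the prime ideals, with the same norms. By the
Birkhoff--Smale theorem, the flow has a basic set with infinitely many closed
orbits. By Theorem \ref{flows}, their norms are powers of one prime $p$. But
only finitely many prime ideals lie over $p$.
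\qed

\section{Nonlinearity of two contractions}\label{seclocal}

In the following subsections we prove Theorem \ref{local}. We keep its
hypotheses, and we suppose, for a contradiction, that $N_g(0)\ne0$. We use the
following notation.

\begin{enumerate}
\item[(i)] A {\it word} is a finite composition of $g_0$ and $g$. Let
$\mathcal W$ be the set of words whose outermost factor is $g$. These words take
values in $g(J)$, which is at positive distance from $0$.
\item[(ii)] Let $K$ be the nonempty compact set such that $K=g_0(K)\cup g(K)$,
and let $K_m=\lambda^{-m}K$. Then $0\in K_{m+1}\subset K_m$. The set $K$ has no
isolated points, because it contains $0$ and $g(0)\ne0$, and the words are
injective contractions.
\item[(iii)] For $h\in\mathcal W$, put
$$F_h=\frac h{h'},\qquad M_h=F_h(0),\qquad B_h=-M_hN_h(0).$$
The function $F_h$ is $C^1$, it does not vanish, and $F_h'=1-F_hN_h$.
\item[(iv)] For $h\in\mathcal W$, put
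$$R_h(x)=F_h(x)-M_h-(1+B_h)x .$$
Then $R_h$ is $C^1$, and $R_h(0)=R_h'(0)=0$.
\end{enumerate}
By (\ref{chain}), the nonlinearities of all words are uniformly bounded. Hence
$|k'(x)|\asymp|k(J)|$ for all words $k$ and all $x\in J$.

\subsection{Exact relations}

We first show that a certain combination of $R_h$ and $R_h'$ must vanish as soon
as it is small.

\begin{lemma}\label{lattice}
For every $h\in\mathcal W$, the number $(\lambda-1)B_h$ is an integer.
\end{lemma}

\begin{lemma}\label{exact}
Let $h,k\in\mathcal W$. For $j\ge0$, put $x_j=\lambda^{-j}k(0)$ and
$$E_j=B_k\frac{R_h(x_j)}{x_j}+R_h'(x_j).$$
If $|E_j|<\lambda^{-2}$ for all $j\ge m$, then $E_m=0$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{lattice}.}
The fixed point $y_n$ of $g_0^n\circ h$ satisfies $\lambda^ny_n=h(y_n)\to h(0)$.
By hypothesis, $\mu_n=\lambda^n/h'(y_n)$ is an integer. Since $1/h'$ is $C^1$,
$$\mu_n=\frac{\lambda^n}{h'(0)}-\frac{h(0)h''(0)}{h'(0)^2}+\co(1)
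=\frac{\lambda^n}{h'(0)}+B_h+\co(1).$$
So the integers $\lambda\mu_n-\mu_{n+1}$ converge to $(\lambda-1)B_h$.
\qed

\bigskip
\noindent{\bf Proof of Lemma \ref{exact}.}
Let $H_j=h\circ g_0^j\circ k\in\mathcal W$. Since $\lambda^{-j}k'(0)=x_j/M_k$, the
chain rule and (\ref{chain}) give
$$M_{H_j}=\frac{F_h(x_j)M_k}{x_j},\qquad
N_{H_j}(0)=N_k(0)+N_h(x_j)\frac{x_j}{M_k}.$$
Therefore
$$B_{H_j}=B_k\frac{F_h(x_j)}{x_j}+F_h'(x_j)-1=\frac{B_kM_h}{x_j}+c+E_j ,$$
where $c=B_k(1+B_h)+B_h$ does not depend on $j$. Since $x_j=\lambda x_{j+1}$,
Lemma \ref{lattice} shows that
$$(\lambda-1)(\lambda B_{H_j}-B_{H_{j+1}})
=(\lambda-1)^2c+(\lambda-1)(\lambda E_j-E_{j+1})$$
is an integer for every $j\ge0$. As $E_j\to0$, the number $(\lambda-1)^2c$ is an
integer. Hence $(\lambda-1)(\lambda E_j-E_{j+1})$ is an integer for every $j\ge0$.
For $j\ge m$ its absolute value is less than $(\lambda^2-1)/\lambda^2$, so
$E_{j+1}=\lambda E_j$. Using again that $E_j\to0$, we get $E_m=0$.
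\qed

\subsection{From a sequence to the Cantor set}

Next we show that the points where Lemma \ref{exact} applies are dense enough to
force $R_h=0$ on $K$ near $0$.

\begin{lemma}\label{dense}
There is $C\ge1$ with the following property. For every $m_0\ge0$, every
$y\in K_{m_0}\setminus\{0\}$ and every $X\ge C$, there are $k\in\mathcal W$ and
$m\ge m_0$ such that $x=\lambda^{-m}k(0)$ satisfies
$$|x-y|\le\frac CX|y|\qquad\text{and}\qquad\frac XC\le|B_k|\le X .$$
\end{lemma}

\begin{lemma}\label{vanish}
For every $h\in\mathcal W$, there is $m_0$ such that
\begin{equation}\label{ode}
N_h(x)=-\frac{B_h}{M_h+(1+B_h)x}\qquad\text{for all }x\in K_{m_0}.
\end{equation}
\end{lemma}

\noindent{\bf Proof of Lemma \ref{dense}.}
By (\ref{chain}) and the uniform bound on the nonlinearities, we can fix $l$ so
large that $b=g_0^l\circ g$ satisfies
$$|N_{w\circ b}(0)|\ge\frac12|N_g(0)|$$
for every word $w$. Hence, for $w\in\mathcal W$,
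\begin{equation}\label{size}
|B_{w\circ b}|\asymp|M_{w\circ b}|\asymp\frac1{|w(J)|}.
\end{equation}
Since $y\ne0$, we can write $y=\lambda^{-m}y'$ with $m\ge m_0$ and $y'\in g(K)$.
There are words $w_1=g,w_2,w_3,\ldots$ such that $y'\in w_j(J)$, and $w_{j+1}$ is
$w_j\circ g_0$ or $w_j\circ g$. The lengths $|w_j(J)|$ tend to zero, and
$|w_{j+1}(J)|\asymp|w_j(J)|$. If $X\ge|B_{g\circ b}|$, let $j$ be the largest index
with $|B_{w_j\circ b}|\le X$, and put $k=w_j\circ b$. By (\ref{size}),
$|B_k|\asymp X$ and $|w_j(J)|\asymp1/X$. Both $k(0)$ and $y'$ lie in $w_j(J)$, and
$|y'|\asymp1$. So $|x-y|\le\lambda^{-m}|w_j(J)|=\cO(|y|/X)$.
\qed

\bigskip
\noindent{\bf Proof of Lemma \ref{vanish}.}
Put
$$\eta=\sup_{x\in\lambda^{-m_0}J}|R_h'(x)|,\qquad
\theta=\sup_{x\in K_{m_0}\setminus\{0\}}\left|\frac{R_h(x)}x\right|\le\eta .$$
Since $R_h'$ is continuous and $R_h'(0)=0$, we can choose $m_0$ such that
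$12C\lambda^2\eta<1$, where $C$ is given by Lemma \ref{dense}.

Suppose that $\theta>0$, and put $X=1/(4\lambda^2\theta)$. Then $X\ge C$. Let
$y\in K_{m_0}\setminus\{0\}$, and take $k$, $m$ and $x$ from Lemma \ref{dense}. For
$j\ge m$, the point $x_j=\lambda^{-j}k(0)$ lies in $K_{m_0}\setminus\{0\}$. So
$$|E_j|\le X\theta+\eta<\lambda^{-2}.$$
By Lemma \ref{exact}, $E_m=0$. Hence
$$|R_h(x)|=\frac{|x|\,|R_h'(x)|}{|B_k|}\le\frac{C\eta}X|x| .$$
Since $|x|\le2|y|$, the mean value theorem gives
$$|R_h(y)|\le|R_h(x)|+\eta|x-y|\le\frac{3C\eta}X|y|=12C\lambda^2\eta\,\theta\,|y| .$$
Taking the supremum over $y$, we get $\theta\le12C\lambda^2\eta\,\theta<\theta$,
which is impossible.

Therefore $R_h=0$ on $K_{m_0}$. This set has no isolated points, so $R_h'=0$ on it
as well. Thus $F_h(x)=M_h+(1+B_h)x$ and $F_h'(x)=1+B_h$ on $K_{m_0}$, and
(\ref{ode}) follows from $N_h=(1-F_h')/F_h$.
\qed

\subsection{Proof of Theorem \ref{local}}

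Let $y_j=\lambda^{-j}g(0)\in K_j$. By Lemma \ref{vanish}, for every
$h\in\mathcal W$ the following limit exists, although $h$ is only $C^2$:
\begin{equation}\label{third}
D_h=\lim_{j\to\infty}\frac{N_h(y_j)-N_h(0)}{y_j}
=\frac{B_h(1+B_h)}{M_h^2}=N_h(0)^2-\frac{N_h(0)}{M_h}.
\end{equation}
We apply this to $H_m=g\circ g_0^m\circ g$. Let
$\phi(x)=-B_g/(M_g+(1+B_g)x)$, which is smooth near $0$. By (\ref{chain}) and
Lemma \ref{vanish}, for $m$ large and all $x\in K$,
$$N_{H_m}(x)=N_g(x)+\lambda^{-m}\phi(\lambda^{-m}g(x))\,g'(x).$$
The last term tends to zero in $C^1(J)$ as $m\to\infty$. Hence
$N_{H_m}(0)\to N_g(0)$ and $D_{H_m}\to D_g$. Also $|M_{H_m}|\to\infty$. Passing to
the limit in (\ref{third}) for $h=H_m$, we get $D_g=N_g(0)^2$. On the other hand,
(\ref{third}) for $h=g$ gives $D_g=N_g(0)^2-N_g(0)/M_g$. So $N_g(0)=0$, contrary to
our assumption.
\qed

\end{document}
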